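\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\vep}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclarePairedDelimiter\abs{|}{|}
\DeclarePairedDelimiter\norm{\Vert}{\Vert}
\DeclarePairedDelimiter\brak{\langle}{\rangle}

\begin{document}

\title[Minami estimates at all energies]{Minami estimates at all energies for random Landau Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Minami estimate, and its analogues of every order, for random Landau Schr\"odinger operators, with the same powers of the volume and of the interval length as on the lattice. For Gaussian potentials and for impurities of random shape, the estimates hold for every magnetic field strength and at every energy, including the Landau levels and the quantum Hall transitions. For Anderson-type potentials with one coupling constant per site, they hold throughout a Landau band once there are enough impurities per flux quantum. We assume no sign condition, no single-site spectral gap, and no localization, and there is no semiclassical error term. The results also hold without a magnetic field and in higher dimensions. The proof replaces rank-one spectral averaging by a comparison of the spectral subspaces of two different potentials.
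\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro.sec}

A random potential broadens the infinitely degenerate levels of the Landau Hamiltonian into bands. Near the edges of a band the states are localized \cite{CH,Wang}, while each band contains an energy at which localization fails \cite{GKS}. The study of individual eigenvalues in these bands starts from two inequalities. The Wegner estimate \cite{Wegner} bounds the probability of finding an eigenvalue in a short interval. The Minami estimate \cite{Minami} says that the probability of finding two is at most a constant times the square of that bound.

Minami's argument relies on the fact that, on a lattice, each random variable multiplies an operator of rank one. No such structure is present in the continuum, where the estimate has been a long-standing problem. Borthwick, Eswarathasan and Hislop \cite{BEH} recently obtained an approximate version for Landau Hamiltonians in strong fields. Here we prove the exact estimate, to all orders, by an argument that makes no reference to the rank or the sign of the perturbations.

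\subsection{Random Landau Schr\"odinger operators}

Let $d\ge2$, let $\mathsf B$ be a real antisymmetric $d\times d$ matrix of norm $B\ge0$, and put
\[
A(x)=\tfrac12\mathsf Bx,\qquad \nabla_A=\nabla-iA,\qquad H_0=(-i\nabla-A)^2.
\]
The main case is $d=2$ and $B>0$, where the spectrum of $H_0$ consists of the Landau levels $(2\ell+1)B$, $\ell\ge0$. Write $Q_j=j+(-\frac12,\frac12)^d$ for $j\in\Z^d$, and $\Lambda=(-\frac L2,\frac L2)^d$ with $L$ an odd positive integer. Let $H_\Lambda$ be the operator $H_0+V$ on $L^2(\Lambda)$ with Dirichlet conditions, and let $N_\Lambda(I)$ be the number of its eigenvalues in $I$, counted with multiplicity.

We consider three kinds of random potential. In each of them, $V_0$ is an arbitrary bounded, real, deterministic background.

\smallskip
\noindent\textbf{(G) Gaussian potentials.} Here $V=V_0+V_1$, where $V_1$ is a real, centered, stationary Gaussian field with continuous sample paths, and
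\[
\bbE[V_1(x)V_1(0)]=\int e^{ik\cdot x}S(k)\,dk,\qquad S(k)\ge c\exp(-C\abs k^\beta)
\]
for some $c,C>0$ and $0<\beta<4$. The covariances $\sigma^2e^{-\abs x^2/r^2}$ and $\sigma^2e^{-\abs x/r}$ are allowed for all $\sigma,r>0$.

\smallskip
\noindent\textbf{(S) Impurities of random shape.} Here
\[
V(x)=V_0(x)+\sum_{j\in\Z^d}\sum_{\nu\ge0}\omega_{j,\nu}\,v_\nu(x-j).
\]
The real functions $v_\nu$ vanish outside $Q_0$ and satisfy $\sum\norm{v_\nu}_\infty<\infty$. Their closed span in $L^d(Q_0)$ contains $L^d(O)$ for some open cube $O\subset Q_0$, which may be arbitrarily small. The variables $\omega_{j,\nu}\in[-1,1]$ are independent, and $\omega_{j,\nu}$ has a density bounded by a constant depending only on $\nu$.

\smallskip
\noindent\textbf{(A) Anderson-type potentials.} Here, with $a,\lambda>0$,
\[
V(x)=V_0(x)+\lambda\sum_{j\in\Z^d}\omega_j\,v_0(x/a-j).
\]
The real function $v_0$ is bounded and compactly supported, with $\int v_0\ne0$. It may change sign. The variables $\omega_j\in[-1,1]$ are independent, with uniformly bounded densities.

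\subsection{Main results}

The estimate of order $n$ is the inequality
\begin{equation}\label{Mn}
\bbE\big[N_\Lambda(I)\,(N_\Lambda(I)-1)\cdots(N_\Lambda(I)-n+1)\big]\le C\,\big(\abs\Lambda\,\abs I\big)^n,
\end{equation}
with $C$ independent of $\Lambda$ and of the interval $I\subset[-E_0,E_0]$. It implies the same bound for $\bbP(N_\Lambda(I)\ge n)$. The case $n=1$ is the Wegner estimate, and $n=2$ is the Minami estimate.

For magnetic operators in the continuum, the case $n=1$ was proved in \cite{CH,CHK} for nonnegative single-site potentials, and in \cite{HLMW} for Gaussian potentials. For $n\ge2$, the estimate is known for the lattice Anderson model \cite{Minami,BHS,GV,CGK09}. In the continuum there are results in one dimension \cite{Klopp} and for point interactions \cite{HKK}, which again have rank one. The proof proposed in \cite{CGK10} for ordinary potentials was found to be incomplete. Dietlein and Elgart \cite{DE} proved a substitute near the bottom of the spectrum, for $B=0$ and $v_0\ge0$. It improves on the Wegner estimate by powers of $1/\abs{\log\abs I}$, which is enough for Poisson statistics.

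The closest result for Landau Hamiltonians is that of \cite{BEH}. It bounds the probability of two eigenvalues in $I$ by
\begin{equation}\label{BEH.eq}
CB^2\abs\Lambda^2\big(\abs I+O(B^{-3})\big)^2 .
\end{equation}
It requires large $B$, an interval at a fixed distance from the Landau level, and a gap condition on the spectrum of a single impurity. At fixed $B$ the error term prevents \eqref{BEH.eq} from reaching the scale $\abs I\sim\abs\Lambda^{-1}$ of the eigenvalue spacing. To our knowledge, \eqref{Mn} with $n\ge2$ does not appear in the literature for any locally bounded random potential in dimension $d\ge2$.

\begin{theorem}[Gaussian potentials]\label{G.thm}
Let $d=2$ or $3$, and let $V$ be of type \textup{(G)}. Then \eqref{Mn} holds for every $B\ge0$, every $E_0>0$, and every $n\ge1$.
\end{theorem}

\begin{theorem}[Random shapes]\label{S.thm}
Let $d\ge2$, and let $V$ be of type \textup{(S)}. Then \eqref{Mn} holds for every $B\ge0$, every $E_0>0$, and every $n\ge1$.
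\end{theorem}

In Theorem~\ref{S.thm} one may take $v_0$ to be any single-site potential of \cite{BEH}, with or without the gap condition, and make $\sum_{\nu\ge1}\norm{v_\nu}_\infty$ as small as desired. For given $n$, $B$ and $E_0$, only finitely many of the $v_\nu$ are needed. The paper \cite{BEH} works on the whole plane with the potential cut off outside $\Lambda$. We prove the same estimates in that geometry in Theorem~\ref{plane.thm}.

\begin{theorem}[Anderson-type potentials]\label{A.thm}
Let $d\ge2$ and $n\ge1$, and let $V$ be of type \textup{(A)}, with $\abs V\le V_{\max}$ for all $\omega$. There is $c>0$, depending only on $d$, $n$ and $v_0$, such that \eqref{Mn} holds whenever
\[
a^2\,(E_0+B+V_{\max})\le c.
\]
\end{theorem}

In the plane, with $V_{\max}\le B$, this covers the whole of the Landau bands $0,\dots,\ell$ once the number $2\pi/(a^2B)$ of impurities per flux quantum exceeds a constant times $\ell+1$.

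Since localization is not assumed, the next statement applies in particular at the energies of the Hall transitions.

\begin{corollary}\label{stat.cor}
Assume the hypotheses of one of the three theorems, for $n=1$ and $n=2$.
\begin{enumerate}
\item The probability that $H_\Lambda$ has two eigenvalues in $[-E_0,E_0]$ at distance at most $s$ is at most $Cs\abs\Lambda^2$.
\item For every $E\in(-E_0,E_0)$, the point processes formed by the eigenvalues of $\abs\Lambda(H_\Lambda-E)$ are tight. Every limit point $\xi$ is a simple point process, and $\bbE[\xi(J)(\xi(J)-1)]\le C\abs J^2$ for all bounded intervals $J$.
\end{enumerate}
\end{corollary}

In the region of localization, \eqref{Mn} for $n=1,2$ is the counting input for the standard proofs of Poisson statistics \cite{Minami,CGK10,GKl}. In \S\ref{mott.sec} we give an application that needs the exact exponent $2$: a continuum version of the bound of Klein, Lenoble and M\"uller \cite{KLM} related to Mott's law.

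Our results have two limitations. We do not track the dependence of $C$ on $B$. Also, the model with exactly one random variable per site and many flux quanta per site is not covered. Theorem~\ref{S.thm} applies to arbitrarily small perturbations of that model, but its constant is not uniform as the perturbation is removed.

The proof starts from the following observation. If $\psi$ and $\psi'$ are normalized eigenfunctions with energies in $I$ for two potentials $V$ and $V'$, then $\abs{\brak{\psi,(V-V')\psi'}}\le\abs I$. We sort potentials into finitely many classes according to the local shape of $n$ such functions. Within a class this inequality confines $V$ in $n$ independent directions, and the resulting volume is $O(\abs I^n)$. No eigenvalue is differentiated, so near-degeneracies cause no difficulty. The sorting is possible when the functions are not much larger in the surrounding cubes, and the contrary case is absorbed into the quantity being estimated.

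Some ingredients have precedents. A Poincar\'e inequality is used in \cite{DE} to show that the impurities distinguish between low-energy eigenfunctions. The restriction to cubes that dominate their surroundings is used in \cite{RV}. Splitting off a Cameron--Martin direction from a Gaussian field is the basis of the Wegner estimate in \cite{HLMW}.

Sections~\ref{local.sec} and~\ref{compare.sec} are deterministic. The main theorems are proved in Section~\ref{proof.sec}, and Section~\ref{add.sec} contains the two supplements. The elliptic estimates are proved in the appendix.

\section{Local weights of a spectral projection}\label{local.sec}

In this section and the next, $H=H_0+V$ acts on an open set $\Omega\subset\R^d$ with Dirichlet conditions. The potential $V$ is a real, locally bounded function on $\R^d$ that is bounded on $\Omega$. Functions on $\Omega$ are extended by zero. Fix $n$, and an interval $I\subset[-E_0,E_0]$ with midpoint $E$ and length $\vep>0$. For $P=\one_I(H)$ we have
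\begin{equation}\label{quasi}
\norm{(H-E)\psi}\le\tfrac12\vep\norm\psi,\qquad\psi\in\ran P.
\end{equation}
Constants may depend on $d$, $n$, and upper bounds for $B$ and $E_0$. They never depend on $\Omega$, on $I$, or on the lattice sites involved.

Let $\chi_j$ be the indicator function of $Q_j$, let $\brak x=(1+\abs x^2)^{1/2}$, and define
\[
\theta_j(x)=c_d\brak{x-j}^{-d-2},\qquad\rho_j(x)=c_d\brak{x-j}^{-d-1},\qquad M_j=1+\sup_x\frac{\abs{V(x)}}{\brak{x-j}}.
\]
The constant $c_d$ is chosen so that $\chi_j\le\theta_j\le\rho_j$. We consider only potentials with $M_j<\infty$. For a finite set $X\subset\Z^d$, we write $\chi_X$, $\theta_X$, $\rho_X$ for the sums over $j\in X$, and $M_X=\max_{j\in X}M_j$.

\begin{lemma}\label{ell.lemma}
Let $j\in\Z^d$, and let $\psi$ be in the domain of $H$.
\begin{enumerate}
\item We have
\[
\int\theta_j\big(\abs\psi^2+\abs{\nabla_A\psi}^2\big)\le CM_j\int\rho_j\abs\psi^2+C\int\theta_j\abs{(H-E)\psi}^2 .
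\]
\item For $\kappa\ge1$ there is an orthogonal projection $\Pi_{j,\kappa}\le\chi_j$ of rank at most $C\kappa^{d/2}$, independent of $V$ and $\psi$, such that
\[
\norm{(\chi_j-\Pi_{j,\kappa})\psi}^2\le\kappa^{-1}\int_{Q_j}\big(\abs\psi^2+\abs{\nabla_A\psi}^2\big).
\]
\item For $\eta>0$ there is $C_\eta$ such that the projections $\Pi_j=\Pi_{j,C_\eta M_j}$ satisfy
\[
\sum_{j\in\Z^d}\norm{(\chi_j-\Pi_j)\psi}^2\le\eta\norm\psi^2,\qquad\psi\in\ran P.
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app.sec}. By part (3), the operator $T_X=P\chi_XP$ is compact. We call its eigenvalues $1\ge w_1\ge w_2\ge\dots\ge0$ the \emph{local weights} at $X$. Our goal is to bound the expectation of
\[
D_X:=w_1w_2\cdots w_n=\norm{\wedge^nT_X},
\]
where $\wedge^nT$ denotes the restriction of $T^{\otimes n}$ to antisymmetric tensors.

If $Y=\{y_1,\dots,y_n\}$, with repetitions allowed in the list, then $T_{\{y_1\}}\otimes\dots\otimes T_{\{y_n\}}\le T_Y^{\otimes n}$. Expanding the tensor power therefore gives
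\begin{equation}\label{subadd}
\norm{\wedge^n(PfP)}\le\sum_{y_1,\dots,y_n}r_{y_1}\cdots r_{y_n}\,D_{\{y_1,\dots,y_n\}}\qquad\text{if }0\le f\le\sum_yr_y\chi_y .
\end{equation}

From now on $X$ has at most $n$ points. Let $m$ be the number of indices $i\le n$ with $w_i\ge\vep$. Choose orthonormal eigenvectors $\psi_i\in\ran P$ of $T_X$ for the nonzero $w_i$, and put
\[
e_i=w_i^{-1/2}\psi_i .
\]
The functions $\chi_Xe_i$ are then orthonormal. We make this choice in a Borel measurable way as a function of $V$, so that all sets of potentials defined below are measurable.

We say that $V$ is \emph{$K$-regular} at $X$ if
\begin{equation}\label{regular}
\int\rho_X\abs{e_i}^2\le K\qquad\text{for }i\le m.
\end{equation}
In that case \eqref{quasi} and Lemma~\ref{ell.lemma}(1) give
\begin{equation}\label{energy}
\norm{(H-E)e_i}^2\le\vep,\qquad\int\theta_X\big(\abs{e_i}^2+\abs{\nabla_Ae_i}^2\big)\le C_KM_X\qquad(i\le m).
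\end{equation}

\begin{lemma}\label{reg.lemma}
If $D_X>0$ and $\norm{\wedge^n(P\rho_XP)}\le KD_X$, then $V$ is $K$-regular at $X$.
\end{lemma}

\begin{proof}
Let $\Gamma=(\brak{e_i,\rho_Xe_j})_{i,j\le n}$. Since $\rho_X\ge\chi_X$, all eigenvalues of $\Gamma$ are at least $1$. Moreover,
\[
D_X\det\Gamma=\det\big(\brak{\psi_i,\rho_X\psi_j}\big)_{i,j\le n}\le\norm{\wedge^n(P\rho_XP)} .
\]
Hence $\det\Gamma\le K$, and all eigenvalues of $\Gamma$ are at most $K$.
\end{proof}

For an open cube $O\subset Q_0$, let $O_X=\bigcup_{j\in X}(O+j)$. We will need the inequality
\begin{equation}\label{obs}
\int_{O_X}\abs e^2\ge\gamma\norm{\chi_Xe}^2\qquad\text{for all }e\in\operatorname{span}(e_1,\dots,e_m).
\end{equation}
When $O=Q_0$ it holds trivially with $\gamma=1$. For smaller $O$ it follows from unique continuation, as shown in the appendix:

\begin{lemma}\label{ucp.lemma}
Let $\Omega=\Lambda$ or $\Omega=\R^d$. Given $\mathsf B$, $O$, $K$ and $M$, there are $\gamma,\vep_0>0$ such that \eqref{obs} holds whenever $\vep\le\vep_0$, $M_X\le M$, and $V$ is $K$-regular at $X$.
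\end{lemma}

\section{Comparison of two potentials}\label{compare.sec}

The aim of this section is Proposition~\ref{class.prop}, which bounds the integral of $D_X$ along suitable finite-dimensional families of potentials. We first show that $k$ orthonormal functions always respond to $k$ independent perturbations, with a constant that does not depend on the functions.

\begin{lemma}\label{test.lemma}
Let $m\le n$, and let $g_1,\dots,g_m$ be orthonormal in $L^2(U)$, where $U\subset\R^d$. For real bounded $f$ put $G_k(f)=(\brak{g_i,fg_j})_{i,j\le k}$. There are real functions $f_1,\dots,f_m$ with $\abs{f_l}\le\one_U$ such that
\[
\norm[\Big]{G_k\Big(\sum_{l\le k}s_lf_l\Big)}_{\HS}\ge c\abs s\qquad\text{for all }k\le m,\ s\in\R^k,
\]
where $c>0$ depends only on $n$.
\end{lemma}

\begin{proof}
Suppose that $f_1,\dots,f_{k-1}$ have been chosen. We work in the real Hilbert space of Hermitian $k\times k$ matrices. Let $\mathcal L$ be the span of $G_k(f_1),\dots,G_k(f_{k-1})$, and let $(Z_\alpha)$ be an orthonormal basis of $\mathcal L$.

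The matrix $R(x)=(\overline{g_i(x)}g_j(x))_{i,j\le k}$ is nonnegative of rank at most one, and $\int R$ is the identity. Put $\tau=\tr R=\norm R_{\HS}$, and let $R^\perp$ be the component of $R$ orthogonal to $\mathcal L$. By the Cauchy--Schwarz inequality, $(\tr Z_\alpha R)^2\le\tau\tr(Z_\alpha^2R)$. Therefore
\[
\tau\norm{R^\perp}_{\HS}\ge\norm{R^\perp}_{\HS}^2\ge\tau\Big(\tau-\sum_\alpha\tr(Z_\alpha^2R)\Big).
\]
Dividing by $\tau$ where it is nonzero and integrating, we obtain
\[
\int\norm{R^\perp}_{\HS}\ge k-\dim\mathcal L\ge1 .
\]
An orthonormal basis of $\mathcal L^\perp$ has at most $k^2$ elements, so one of them, $Y$, satisfies $\int\abs{\tr YR}\ge k^{-2}$. Define $f_k=\operatorname{sgn}\tr YR$ on $U$, and $f_k=0$ elsewhere.

Let $f=\sum_{l\le k}s_lf_l$. Then $\tr(YG_k(f))=s_k\int\abs{\tr YR}$, and hence $\abs{s_k}\le k^2\norm{G_k(f)}_{\HS}$. Since $\norm{G_k(f_k)}_{\HS}\le k$ and $G_{k-1}$ is a submatrix of $G_k$, we also have
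\[
\norm{G_{k-1}(f-s_kf_k)}_{\HS}\le(1+k^3)\norm{G_k(f)}_{\HS}.
\]
The induction hypothesis now bounds $s_1,\dots,s_{k-1}$.
\end{proof}

The next lemma takes the place of spectral averaging.

\begin{lemma}\label{int.lemma}
Let $\mathcal A\subset\R^m$ and $p_1,\dots,p_m:\mathcal A\to(0,1]$ be Borel, and let $b>0$. Suppose that for every $k\le m$,
\[
p_k(t)\,p_k(t')\,(t_k-t_k')^2\le b^2
\]
whenever $t,t'\in\mathcal A$ and $t_l=t'_l$ for all $l>k$. Then $\int_{\mathcal A}p_1\cdots p_m\,dt\le(6b)^m$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal A$ is nonempty. Let $p^*=\sup p_m$, and choose $t^0\in\mathcal A$ with $p_m(t^0)\ge p^*/2$. The hypothesis for $k=m$ applies to all pairs of points, so
\[
p_m(t)\le\min\Big\{p^*,\ \frac{2b^2}{p^*(t_m-t_m^0)^2}\Big\}\qquad(t\in\mathcal A).
\]
The right side depends only on $t_m$, and its integral over $\R$ is $4\sqrt2\,b\le6b$. For fixed $t_m$, the section of $\mathcal A$ satisfies the hypothesis with $m-1$ in place of $m$. The claim follows by induction and Fubini's theorem.
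\end{proof}

The functions $f_l$ of Lemma~\ref{test.lemma} need not be directions in which the random potential can move, but a weak approximation will suffice. We call a real bounded function $u$ a \emph{$\delta$-copy} of $f$ at $X$ if
\begin{equation}\label{copy}
\abs[\Big]{\int(u-f)F}\le\delta\int\theta_X\big(\abs F+\abs{\nabla F}\big)\qquad\text{for all }F\in W^{1,1}(\R^d).
\end{equation}

\begin{proposition}\label{class.prop}
Given $K$ and $\gamma$, there are $c_0\in(0,1]$ and $C$ with the following property. Fix $\Omega$, $I$, $X$, $O$ and $M\ge1$. Consider the potentials that are $K$-regular at $X$ and satisfy \eqref{obs} and $M_X\le M$. They can be partitioned into at most $\exp(CM^{d/2})$ classes, on each of which $m$ is constant.

To each class $\mathcal C$ belong real functions $f_1,\dots,f_m$ with $\abs{f_l}\le\one_{O_X}$. If $u_1,\dots,u_m$ are $\delta$-copies of these, with $\delta=c_0M^{-1/2}$, then the $u_l$ are linearly independent, and
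\begin{equation}\label{slice}
\sup_V\int_{\R^m}(\one_{\mathcal C}D_X)\Big(V+\sum_{l\le m}t_lu_l\Big)\,dt\le C\vep^n .
\end{equation}
For $m=0$ the integral is read as the value of the integrand.
\end{proposition}

\begin{proof}
Let $\eta\in(0,1)$ be chosen below. By \eqref{energy} and Lemma~\ref{ell.lemma}(2), there is a projection $\Pi\le\chi_X$, independent of $V$ and of rank at most $C_{K,\eta}M^{d/2}$, with $\norm{(\chi_X-\Pi)e_i}\le\eta$ for $i\le m$. Partition the unit ball of $\ran\Pi$ into at most $\exp(C_{K,\eta}M^{d/2})$ Borel sets of diameter at most $\eta$. We put two potentials in the same class if they have the same $m$ and, for every $i\le m$, their vectors $\Pi e_i$ lie in the same set. The number of classes is as claimed. Within a class,
\begin{equation}\label{close}
\norm{\chi_X(e_i-e_i')}\le3\eta\qquad(i\le m).
\end{equation}

Fix a nonempty class and one of its members, with vectors $e_i^0$. Apply the Gram--Schmidt process to the restrictions of $e^0_1,\dots,e^0_m$ to $O_X$, and take $f_1,\dots,f_m$ from Lemma~\ref{test.lemma}. The change of basis is triangular, and by \eqref{obs} its norm is at most $\gamma^{-1/2}$. Thus, with $c_1=c\gamma$,
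\begin{equation}\label{lower0}
\norm[\Big]{\Big(\sum_{l\le k}s_l\brak{e_i^0,f_le_j^0}\Big)_{i,j\le k}}_{\HS}\ge c_1\abs s\qquad(k\le m,\ s\in\R^k).
\end{equation}

Now let $V$ and $V'$ be any two members of the class, and let $i,j\le m$. The product $F=\overline{e_i}e_j'$ lies in $W^{1,1}(\R^d)$, with
\[
\nabla F=\overline{\nabla_Ae_i}\,e_j'+\overline{e_i}\,\nabla_Ae_j'.
\]
By \eqref{regular}, \eqref{energy} and the Cauchy--Schwarz inequality, $\int\theta_X(\abs F+\abs{\nabla F})\le C_KM^{1/2}$. Together with \eqref{copy} and \eqref{close}, this gives
\[
\abs{\brak{e_i,u_le_j'}-\brak{e_i^0,f_le_j^0}}\le C_Kc_0+6\eta .
\]
Choose $c_0$ and $\eta$ so that the right side is at most $c_1/(2n^2)$. Then \eqref{lower0} yields
\begin{equation}\label{lower}
\norm[\Big]{\Big(\sum_{l\le k}s_l\brak{e_i,u_le_j'}\Big)_{i,j\le k}}_{\HS}\ge\frac{c_1}2\abs s\qquad(k\le m,\ s\in\R^k).
\end{equation}
In particular, the $u_l$ are linearly independent.

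For an upper bound, note that $H=H_0+V$ and $H'=H_0+V'$ have the same domain, so
\[
\brak{\psi_i,(V-V')\psi_j'}=\brak{(H-E)\psi_i,\psi_j'}-\brak{\psi_i,(H'-E)\psi_j'} .
\]
By \eqref{quasi} this has modulus at most $\vep$. Since the weights are in decreasing order,
\begin{equation}\label{upper}
\abs{\brak{e_i,(V-V')e_j'}}\le\vep\,(w_kw_k')^{-1/2}\qquad(i,j\le k).
\end{equation}
If $V-V'=\sum_{l\le k}s_lu_l$, then \eqref{lower} and \eqref{upper} give
\[
w_k\,w_k'\,s_k^2\le(2n\vep/c_1)^2 .
\]

For an arbitrary base point $V$, we can therefore apply Lemma~\ref{int.lemma} to the set $\mathcal A=\{t:V+\sum t_lu_l\in\mathcal C\}$, with $p_k=w_k$ and $b=2n\vep/c_1$. By the definition of $m$ we have $D_X\le\vep^{n-m}w_1\cdots w_m$, and \eqref{slice} follows.
\end{proof}

\section{The random models: proofs of the main theorems}\label{proof.sec}

In case (A) we first rescale lengths by $\mu^{1/2}$ and energies by $\mu^{-1}$, where $\mu=E_0+B+V_{\max}$. After this change,
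\[
E_0,\ B,\ V_{\max}\le1,
\]
and the hypothesis of Theorem~\ref{A.thm} reads $a^2\le c$. The rescaled box need not be a union of unit cubes, but it meets at most $C\abs\Lambda$ of them, which is all that we use. In cases (G) and (A) we put $O=Q_0$. In case (S), $O$ is the cube in the definition of the model.

\subsection{Averaging in finitely many directions}

\begin{lemma}\label{avg.lemma}
Let $0<\delta\le1$. In case \textup{(A)}, assume that $a\le c_2\delta$, where $c_2>0$ depends only on $d$ and $v_0$. Then one can assign to every real $f$ with $\abs f\le\one_{O_X}$ a $\delta$-copy at $X$ in such a way that the following holds.

Let $u_1,\dots,u_m$, with $m\le n$, be linearly independent copies of this kind. Let $\Phi\ge0$ be a measurable function of the potential, and put
\[
\Phi^*=\sup_V\int_{\R^m}\Phi\Big(V+\sum t_lu_l\Big)\,dt .
\]
In cases \textup{(S)} and \textup{(A)} we have $\bbE[\Phi]\le C_\delta\Phi^*$. In case \textup{(G)}, for every $M\ge1$ and every set $Z$ of at most $2n$ sites,
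\[
\bbE\big[\Phi\,\one_{\{M_Z\ge M\}}\big]\le C\exp\big(C\delta^{-\beta}-cM^2\big)\,\Phi^* .
\]
The constants depend on the model, but not on $X$, $Z$, or the functions copied.
\end{lemma}

\begin{proof}
\emph{Copies in case} (A). Let $\bar f_j$ be the mean of $f$ over $aQ_j$, let $v=v_0/\int v_0$, and put $u=\sum_j\bar f_j\,v(\cdot/a-j)$. Then $u-f$ is the sum of the functions
\[
\bar f_j\,v(\cdot/a-j)-f\one_{aQ_j}.
\]
Each has integral zero, is bounded by $C$, and is supported in a ball of radius $Ca$ about $aj$. By the Poincar\'e inequality, its integral against $F$ is at most $Ca$ times the integral of $\abs{\nabla F}$ over that ball. The balls have bounded overlap. For $a\le1$, those that occur lie at bounded distance from $X$, where $\theta_X\ge c$. Hence $u$ is a $Ca$-copy of $f$, with $C$ depending only on $d$ and $v_0$.

\emph{Copies in case} (S). Divide $O$ into congruent cubes of side at most $c\delta$, and use the same division in each translate $O+j$. By the Poincar\'e inequality, the function obtained by averaging $f$ over these cubes is a $\delta/2$-copy of $f$. Now approximate the indicator function of each small cube in $L^d(Q_0)$ by a fixed finite real combination of the $v_\nu$. By the embedding $W^{1,1}(Q_0)\subset L^{d/(d-1)}(Q_0)$, sufficiently good approximations give a $\delta$-copy
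\[
u=\sum_{j\in X}\sum_{\nu\le\nu_0}\xi_{j,\nu}\,v_\nu(\cdot-j),
\]
in which $\nu_0$ and the coefficients are bounded in terms of $\delta$.

\emph{Averaging in cases} (S) \emph{and} (A). Adding $t_lu_l$ to $V$ amounts to adding $t_l\xi_l$ to $\omega$. The vectors $\xi_1,\dots,\xi_m$ are linearly independent, have bounded length, and involve a bounded number of coordinates. Condition on all other coordinates. The remaining ones have a bounded joint density, supported in a ball of bounded radius. Integrate first parallel to the span of the $\xi_l$, where the volume element is at most $\prod\abs{\xi_l}\,dt$, and then over the orthogonal complement. This gives $\bbE[\Phi]\le C_\delta\Phi^*$.

\emph{Copies in case} (G). Fix a real Schwartz function $\varphi$ with $\int\varphi=1$, whose Fourier transform is supported in the unit ball. For $h\le1$ let $u=f*h^{-d}\varphi(\cdot/h)$. Then
\[
\int(u-f)F=\iint f(x)\varphi(y)\big(F(x+hy)-F(x)\big)\,dx\,dy .
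\]
Since $\chi_X(z-y)\le C\brak y^{d+2}\theta_X(z)$, the right side is bounded in modulus by $Ch\int\theta_X\abs{\nabla F}$. So $u$ is a $\delta$-copy when $h=c\delta$.

Write $u(x)=\int e^{ik\cdot x}\hat u(k)\,dk$. As $\hat u$ is supported in $\abs k\le1/h$, the norm of $u$ in the Cameron--Martin space $\mathcal H$ of $V_1$ satisfies
\begin{equation}\label{CM}
\norm u_{\mathcal H}^2=\int\frac{\abs{\hat u(k)}^2}{S(k)}\,dk\le C\exp(C\delta^{-\beta}).
\end{equation}

\emph{Averaging in case} (G). Let $h_1,\dots,h_m$ be an $\mathcal H$-orthonormal basis of the span of the $u_l$. Then
\[
V_1=V^\perp+\sum s_lh_l,
\]
where $s$ is a standard Gaussian vector independent of $V^\perp$; see \cite{Bog}. We have $\norm{\sum s_lh_l}_\infty\le\sigma\abs s$, where $\sigma^2=\int S$.

Put $\abs V_*=\max_{j\in Z}\sup_x\abs{V(x)}/\brak{x-j}$. By Fernique's theorem \cite{Bog}, the supremum of $\abs{V_1}$ over a unit cube has a Gaussian tail. Stationarity and a union bound then give $\bbP(\abs{V_1}_*\ge r)\le Ce^{-cr^2}$. The same bound, with $2C$, holds for $V^\perp$, because it is the average of the two fields $V^\perp\pm\sum s_lh_l$, each of which has the law of $V_1$.

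Let $r=\frac12\max\{0,M-1-\norm{V_0}_\infty\}$. If $M_Z\ge M$, then $\abs{V^\perp}_*\ge r$ or $\sigma\abs s\ge r$. Hence
\[
\one_{\{M_Z\ge M\}}\,e^{-\abs s^2/2}\le\one_{\{\abs{V^\perp}_*\ge r\}}+e^{-r^2/2\sigma^2}.
\]
Multiply by $\Phi$ and integrate over $s$ at fixed $V^\perp$. The substitution $\sum s_lh_l=\sum t_lu_l$ has Jacobian at most $\prod\norm{u_l}_{\mathcal H}$. Averaging over $V^\perp$ and using \eqref{CM} completes the proof.
\end{proof}

\subsection{The local estimate}

\begin{proposition}\label{local.prop}
Assume the hypotheses of Theorem~\ref{G.thm}, \ref{S.thm} or~\ref{A.thm}, and let $q\ge0$. For all nonempty sets $X$ and $Z$ of at most $n$ sites,
\[
\bbE\big[M_Z^q\,D_X\big]\le C\abs I^n,
\]
with $C$ independent of $\Lambda$, $I$, $X$ and $Z$.
\end{proposition}

\begin{proof}
Fix $Z$, and let $\Sigma$ be the supremum of $\bbE[M_Z^qD_Y]$ over all sets $Y$ of at most $n$ sites. It is finite, because $D_Y\le1$ and $M_Z$ has all moments.

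The numbers $r_y=\sup_{Q_y}\rho_X$ have sum at most some $C_1$ depending only on $d$ and $n$. By \eqref{subadd},
\[
\bbE\big[M_Z^q\norm{\wedge^n(P\rho_XP)}\big]\le C_1^n\,\Sigma .
\]
Put $K=2C_1^n$, and let $\mathcal R_X$ be the event that $V$ is $K$-regular at $X$. By Lemma~\ref{reg.lemma},
\[
D_X\le K^{-1}\norm{\wedge^n(P\rho_XP)}+D_X\one_{\mathcal R_X}.
\]
Multiply by $M_Z^q$ and take expectations. The first term on the right contributes at most $\Sigma/2$, and so
\begin{equation}\label{absorb}
\Sigma\le2\sup_X\bbE\big[M_Z^q\,D_X\one_{\mathcal R_X}\big].
\end{equation}
It remains to bound the right side by $C\vep^n$.

In case (A) we have $M_j\le2$ for all $j$. We use Proposition~\ref{class.prop} with $M=2$ and $\gamma=1$. The resulting $\delta$ depends only on $d$ and $n$, and the hypothesis on $a$ is chosen to give $a\le c_2\delta$. Lemma~\ref{avg.lemma}, applied to $\Phi=\one_{\mathcal C}D_X$, shows that each class contributes at most $C\vep^n$. The number of classes is bounded.

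In case (S) the $M_j$ are again uniformly bounded. For $\vep\le\vep_0$ we argue in the same way, with $\gamma$ and $\vep_0$ from Lemma~\ref{ucp.lemma}. For $\vep>\vep_0$ the claim follows from $D_X\le1$.

In case (G) we split the expectation over the events $M/2\le M_{X\cup Z}<M$, where $M=2,4,8,\dots$. On each of them we apply Proposition~\ref{class.prop} with $\gamma=1$, and Lemma~\ref{avg.lemma} with $\delta=c_0M^{-1/2}$ and the set $X\cup Z$. This gives
\[
\bbE\big[M_Z^qD_X\one_{\mathcal R_X}\big]\le C\vep^n\sum_MM^q\exp\big(CM^{d/2}+CM^{\beta/2}-cM^2\big).
\]
The series converges, since $d<4$ and $\beta<4$.
\end{proof}

\subsection{Wegner and Minami estimates}

\begin{proof}[Proof of Theorems~\ref{G.thm}, \ref{S.thm} and~\ref{A.thm}]
Take $\eta=\frac12$ in Lemma~\ref{ell.lemma}(3). Then
\begin{equation}\label{frame}
P\le2\sum_jP\,\Pi_jP,
\end{equation}
where $j$ runs over the at most $C\abs\Lambda$ sites whose cubes meet $\Lambda$. Taking $n$th tensor powers as in the derivation of \eqref{subadd}, and then the trace over antisymmetric tensors, we find
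\[
\binom{N_\Lambda(I)}n=\tr\wedge^nP\le2^n\sum_{j_1,\dots,j_n}\tr\wedge^n(P\,\Pi_YP).
\]
Here $Y=\{j_1,\dots,j_n\}$ and $\Pi_Y=\sum_{j\in Y}\Pi_j$. We have $\Pi_Y\le\chi_Y$, and the rank of $\Pi_Y$ is at most $CM_Y^{d/2}$. Each term is therefore at most $CM_Y^{nd/2}D_Y$. By Proposition~\ref{local.prop} its expectation is at most $C\abs I^n$. There are at most $C\abs\Lambda^n$ terms, which proves \eqref{Mn}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stat.cor}]
For (1) we may assume $s\le E_0$. There is a family of $O(1/s)$ subintervals of $[-E_0,E_0]$, of length $2s$, such that any two points at distance at most $s$ lie in one of them. Sum \eqref{Mn} with $n=2$ over this family.

In (2), tightness follows from \eqref{Mn} with $n=1$. The number of points in an open interval is lower semicontinuous under vague convergence, so the bound for $n=2$ passes to any limit point. The covering argument just used then shows that the limit has no double points.
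\end{proof}

\section{Additional estimates}\label{add.sec}

\subsection{Potentials supported in a box}

We now turn to the geometry of \cite{BEH}. In this setting the Landau levels belong to the essential spectrum, so the interval has to avoid them.

\begin{theorem}\label{plane.thm}
Let $d=2$ and $B>0$, and let $V$ be of type \textup{(S)}. Let $N_\Lambda(I)$ now count the eigenvalues of $H=H_0+\one_\Lambda V$ on $L^2(\R^2)$. For all $n$, $E_0$ and $b_0>0$, the estimate \eqref{Mn} holds for the intervals $I\subset[-E_0,E_0]$ at distance at least $b_0$ from the Landau levels. So does Proposition~\ref{local.prop}, for $X\subset\Lambda$.
\end{theorem}

\begin{proof}
For $\psi\in\ran P$ we have
\[
\psi=(H_0-E)^{-1}\big[(H-E)\psi-\one_\Lambda V\psi\big].
\]
By \eqref{quasi}, it follows that for $\vep\le b_0$,
\begin{equation}\label{inside}
\norm{\one_\Lambda\psi}^2\ge c_3\norm\psi^2
\end{equation}
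with $c_3>0$. The Combes--Thomas bound $\norm{\chi_j(H_0-E)^{-1}\chi_k}\le Ce^{-c\abs{j-k}}$ (see \cite{GK}) shows that the resolvent is bounded on $L^2(\rho_X\,dx)$, uniformly in $X$. Hence also
\begin{equation}\label{outside}
\int\rho_X\abs\psi^2\le C\int_\Lambda\rho_X\abs\psi^2+C\vep^2\norm\psi^2 .
\end{equation}

Repeat the proof of Proposition~\ref{local.prop}, using only sets of sites in $\Lambda$, and with $\one_\Lambda\rho_X$ in place of $\rho_X$. The proof of Lemma~\ref{reg.lemma} now gives $\int_\Lambda\rho_X\abs{e_i}^2\le K$. For $i\le m$ we have $\norm{e_i}^2\le1/\vep$, so \eqref{outside} yields \eqref{regular} with a larger constant. The copies constructed for case (S) are supported in the cubes $Q_j$, $j\in X$, and are unaffected by the cutoff. The rest of that proof is unchanged.

For $\vep\le b_0$, combine \eqref{inside} with Lemma~\ref{ell.lemma}(3) for $\eta=c_3/2$. This gives \eqref{frame} with $2/c_3$ in place of $2$, and \eqref{Mn} follows as before. The same inequality gives the deterministic bound $N_\Lambda(I)\le C\abs\Lambda$. By subdivision this bound extends to $\vep>b_0$, where it implies \eqref{Mn}.
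\end{proof}

\subsection{A bound of Mott type}\label{mott.sec}

By the Kubo formula, the zero-temperature conductivity at Fermi energy $E$, averaged over frequencies up to $\vep/2$, is controlled by the matrix elements of the position operator between states with energies in $[E-\vep/2,E+\vep/2]$. Klein, Lenoble and M\"uller \cite{KLM} estimated these on the lattice by combining localization with the Minami estimate. We follow their idea.

Let $H$ be the operator of Theorem~\ref{S.thm}, of Theorem~\ref{A.thm} for $n\le3$, or of Theorem~\ref{plane.thm}. Let $J$ be an interval to which that theorem applies, and let $\phi_p$ be the orthonormal eigenfunctions with eigenvalues $E_p\in J$. We \emph{assume} localization in the following form: for some $\alpha>0$ and $0<\zeta\le1$, uniformly in $\Lambda$,
\begin{equation}\label{loc}
\bbE\sum_pa_p\le C\abs\Lambda,\qquad a_p:=\iint e^{\alpha\abs{x-y}^\zeta}\abs{\phi_p(x)}^2\abs{\phi_p(y)}^2\,dx\,dy .
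\end{equation}

\begin{proposition}\label{mott.prop}
Under \eqref{loc}, for intervals $I\subset J$ of sufficiently small length $\vep$,
\[
\limsup_{L\to\infty}\frac1{\abs\Lambda}\,\bbE\sum_{\substack{p\ne q\\E_p,E_q\in I}}\abs{\brak{\phi_q,x_1\phi_p}}^2\le C\vep^2\abs{\log\vep}^{(d+2)/\zeta}.
\]
\end{proposition}

\begin{proof}
All indices refer to eigenvalues in $I$. Choose $y_p\in\R^d$ such that $\int e^{\alpha\abs{x-y_p}^\zeta}\abs{\phi_p}^2\le a_p$. By orthogonality we may replace $x_1$ by $(x-y_p)_1$ in the matrix element. The Bessel and Cauchy--Schwarz inequalities then give
\begin{equation}\label{bessel}
\sum_{q\ne p}\abs{\brak{\phi_q,x_1\phi_p}}^2\le\int\abs{x-y_p}^2\abs{\phi_p}^2\le Ca_p^{1/2}.
\end{equation}
Call $p$ \emph{tame} if $a_p\le\vep^{-4}$. Otherwise $a_p^{1/2}\le\vep^2a_p$. By \eqref{loc}, the pairs in which some member is not tame contribute at most $C\vep^2\abs\Lambda$ to the expectation.

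Let $R=C\abs{\log\vep}^{1/\zeta}$, and let $U_p$ be the ball of radius $R$ about $y_p$. If the constant is large enough, then for tame $p$,
\begin{equation}\label{tail}
\int_{U_p^c}\brak{x-y_p}^2\abs{\phi_p}^2\le\vep^4 .
\end{equation}
For $z\in\R^d$, let $N(z)$ count the tame $p$ with $\abs{y_p-z}\le3R$. Let $Y$ be the set of sites whose cubes meet $\{x\in\Lambda:\abs{x-z}\le4R\}$. It has at most $CR^d$ points.

Inequality \eqref{inside} holds in all three settings, with $c_3=1$ for Dirichlet conditions. Together with \eqref{tail}, it shows that the $k$th local weight at $Y$ is at least $c_3-k\vep^4$ when $k\le N(z)$. On the other hand, by Lemma~\ref{ell.lemma}(3), at most $CR^d$ of these weights exceed $c_3/4$. Using also \eqref{subadd} and Proposition~\ref{local.prop}, we conclude that
\begin{equation}\label{Nz}
N(z)\le CR^d,\qquad\bbP(N(z)\ge k)\le C(R^d\vep)^k\quad(k=2,3).
\end{equation}

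The tame centers lie within distance $R$ of $\Lambda$. For large $L$ this region is covered by $C\abs\Lambda R^{-d}$ balls of radius $R$. By \eqref{Nz}, the expected number of tame $p$ with another tame center within distance $2R$ is at most
\[
C\abs\Lambda R^{-d}\big(R^{2d}\vep^2+R^{4d}\vep^3\big)\le C\abs\Lambda R^d\vep^2 .
\]
By \eqref{bessel} and \eqref{tail}, each such $p$ contributes at most $R^2+1$. This gives the main term $C\abs\Lambda R^{d+2}\vep^2$.

There remain the tame pairs with $\abs{y_p-y_q}>2R$. Split $\brak{\phi_q,(x-y_p)_1\phi_p}$ into its parts outside and inside $U_p$. For fixed $p$, the squares of the outer parts sum to at most $\vep^4$, by Bessel's inequality and \eqref{tail}. The inner part is at most $R\norm{\one_{U_p}\phi_q}$. For fixed $q$ these balls $U_p$ avoid $U_q$ and have overlap at most $CR^d$, so the squares of the inner parts sum to at most $CR^{d+2}\vep^4$. The expected number of indices is at most $C\abs\Lambda$, so these pairs contribute less than the main term.
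\end{proof}

\appendix

\section{Elliptic estimates}\label{app.sec}

We use magnetic translations to move between cubes. If $\psi(x)=e^{iA(j)\cdot x}\phi(x-j)$, then $\nabla_A\psi(x)=e^{iA(j)\cdot x}(\nabla_A\phi)(x-j)$. Estimates on $Q_j$ thus reduce to estimates on $Q_0$, where $A$ is bounded.

\begin{proof}[Proof of Lemma~\ref{ell.lemma}]
The function $\theta_j\psi$ lies in the form domain, and
\[
\operatorname{Re}\brak{\theta_j\psi,(H-E)\psi}=\int\theta_j\abs{\nabla_A\psi}^2+\operatorname{Re}\int\overline\psi\,\nabla\theta_j\cdot\nabla_A\psi+\int\theta_j(V-E)\abs\psi^2 .
\]
Since $\abs{\nabla\theta_j}\le(d+2)\theta_j$ and $\theta_j\abs V\le M_j\rho_j$, part (1) follows from the Cauchy--Schwarz inequality.

For (2) it suffices to take $j=0$. On $Q_0$ we have $\abs{\nabla\psi}^2\le C_B(\abs\psi^2+\abs{\nabla_A\psi}^2)$. Let $\Pi_{0,\kappa}$ be the projection onto the eigenfunctions of the Neumann Laplacian on $Q_0$ with eigenvalue at most $C_B\kappa$.

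By (1) and (2), with $\kappa=C_\eta M_j$,
\[
\norm{(\chi_j-\Pi_j)\psi}^2\le\frac C{C_\eta}\int\rho_j\big(\abs\psi^2+\abs{(H-E)\psi}^2\big).
\]
The function $\sum_j\rho_j$ is bounded. Summing over $j$ and using \eqref{quasi} gives (3) when $C_\eta$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ucp.lemma}]
If the lemma fails, there is a sequence of operators, sets $X$, and functions $e\in\operatorname{span}(e_1,\dots,e_m)$ with
\[
\vep\to0,\qquad\norm{\chi_Xe}=1,\qquad\int_{O_X}\abs e^2\to0 .
\]
For each term choose $j\in X$ with $\norm{\chi_je}^2\ge1/n$. Then $Q_j\subset\Omega$. Translate the restriction of $e$ from $Q_j$ to $Q_0$.

By \eqref{energy}, the resulting functions $\phi_k$ are bounded in $H^1(Q_0)$, and $(H_0+W_k)\phi_k\to0$ in $L^2(Q_0)$. Here $W_k$ is the translate of $V-E$, which is uniformly bounded because $M_X\le M$. Along a subsequence, $\phi_k\to\phi$ strongly in $L^2$ and weakly in $H^1$, and $W_k\to W$ in the weak-$*$ topology of $L^\infty$. Hence $(H_0+W)\phi=0$ in $Q_0$, $\norm\phi^2\ge1/n$, and $\phi=0$ on $O$.

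It follows that $\phi\in H^2_{\rm loc}(Q_0)$ and $\abs{\Delta\phi}\le C(\abs\phi+\abs{\nabla\phi})$. On a connected open set, a function with these properties that vanishes on a nonempty open subset vanishes identically \cite[\S17.2]{Hor}. This is a contradiction.
\end{proof}

\end{document}
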